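\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\rd}{{\rm d}}
\newcommand{\rdV}{{\rm dV}}
\DeclareMathOperator{\curl}{curl}
\newcommand{\ip}{\lrcorner\,}
\newcommand{\w}{\wedge}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Knotted minimizers of the K\"ahler energy]{Knotted minimizers of the K\"ahler energy and an arithmetic gap in the Chern--Simons--Sobolev inequality}
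\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all large $k$, we determine the least value of the conformal energy $\int\abs{u^*\omega}^{3/2}$ among maps $u:\Sp^3\to\CP^1$ of Hopf invariant $k(k+1)$, and we classify the minimizers. Up to symmetries there is only one, an explicit soliton of Aratyn--Ferreira--Zimerman whose generic fibers are $(k,k+1)$ torus knots. No symmetry is imposed on the competitors. The corresponding result holds for every exponent $q\geq3/2$, with a stability estimate. The case $q=2$ shows that almost minimizers of the Faddeev--Skyrme energy on small spheres are knotted in these classes.

We also show that the Chern--Simons--Sobolev inequality on $\Sp^3$ is optimal in the Hopf class $Q$ if and only if $\abs Q$ is a perfect square. Both results come from a new inequality which expresses that the fibers of a map are closed curves.
\end{abstract}

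\maketitle
\tableofcontents

\section{Introduction}

Let $\omega$ be the K\"ahler form of $\CP^1$, normalized to have area $\pi$. If $u:\Sp^3\to\CP^1$ is smooth and $u^*\omega=\rd\alpha$, then
\[
 Q(u)\coloneqq\frac1{\pi^2}\int_{\Sp^3}\alpha\w\rd\alpha\in\mathbb Z
\]
is the Hopf invariant of $u$. The formula extends to $u\in W^{1,3}(\Sp^3,\CP^1)$. We study the energies
\[
 \cF_q(u)\coloneqq\int_{\Sp^3}\abs{u^*\omega}^q\,\rdV,\qquad q\geq\frac32 .
\]
The energy $\cF_{3/2}$ is conformally invariant. It is the three-dimensional case of the K\"ahler $p$-energy of Zhang \cite{Zhang26}, and on $\R^3$ it is the energy of Aratyn--Ferreira--Zimerman \cite{AFZ99}. The sharp Chern--Simons--Sobolev inequality, due to Wang--Zhang \cite{WZ26} in this dimension and extended to $\Sp^{2n+1}$ with $n$ odd in \cite{Zhang26}, reads
\begin{equation}\label{eq:CSS}
 \cF_{3/2}(u)\geq2\pi^2\abs{Q(u)}^{3/4}.
\end{equation}
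Equality holds for the Hopf map, whose fibers are round circles. Much of the interest in such energies, however, comes from the proposal of Faddeev--Niemi \cite{FN97} that ground states of higher charge are \emph{knots}. This leads to the problem of finding the minimizers in the other homotopy classes.

There are explicit candidates. Write the points of $\Sp^3\subset\mathbb C^2$ as $(z_1,z_2)$, and put $t=\abs{z_1}^2-\abs{z_2}^2$ and $\vartheta_i=\arg z_i$. For positive integers $m,l$ and $q'=q/(q-1)$, let
\[
 K=m\,\partial_{\vartheta_1}+l\,\partial_{\vartheta_2},\qquad \abs K^2=\frac{m^2(1+t)+l^2(1-t)}2,
\]
and let $\sigma$ be the increasing diffeomorphism of $[-1,1]$ with $\sigma'(t)$ proportional to $\abs K^{-q'}$. We call
\begin{equation}\label{eq:seifert}
 u_{m,l}\coloneqq\Big[\sqrt{1+\sigma(t)}\,e^{il\vartheta_1}:\sqrt{1-\sigma(t)}\,e^{im\vartheta_2}\Big]
\end{equation}
a \emph{Seifert map}. It is a Lipschitz critical point of $\cF_q$ with Hopf invariant $ml$. If $m$ and $l$ are coprime, all but two of its fibers are $(m,l)$ torus knots. For $q=3/2$ these maps are the solitons found in \cite{AFZ99}.

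Our main result is that infinitely many of these knots are global minimizers.

\begin{theorem}\label{thm1.1}
There is $k_0$ such that for $k\geq k_0$ every $u\in W^{1,3}(\Sp^3,\CP^1)$ with $Q(u)=k(k+1)$ satisfies the sharp inequality
\[
 \int_{\Sp^3}\abs{u^*\omega}^{3/2}\,\rdV\geq2\pi^2\sqrt{\frac{k(k+1)(2k+1)}2}.
\]
The Lipschitz minimizers are precisely the maps $h\circ u_{k+1,k}\circ\Phi$, where $\Phi\in{\rm Conf}^+(\Sp^3)$ and $h$ is a bi-Lipschitz homeomorphism of $\CP^1$ with $h^*\omega=\omega$. The infimum over smooth maps has the same value and is not attained.
\end{theorem}

This value is strictly larger than the right-hand side of \eqref{eq:CSS}. The next theorem shows that such a gap is the rule.

\begin{theorem}\label{thm1.2}
Let $q\geq3/2$ and $Q\neq0$. The infimum of $\cF_q$ over smooth maps of Hopf invariant $Q$ equals $2\pi^2\abs Q^{q/2}$ if $\abs Q$ is a perfect square, and is strictly larger otherwise.
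\end{theorem}

Theorem~\ref{thm1.1} is the conformal case of a result for all exponents. Let $G_q={\rm Conf}^+(\Sp^3)$ if $q=3/2$, and $G_q={\rm SO}(4)$ if $q>3/2$.

\begin{theorem}\label{thm1.3}
For each $q\geq3/2$ there are $k_0(q)$ and $c_q>0$ with the following property. Let $k\geq k_0(q)$, and let $u\in W^{1,3}(\Sp^3,\CP^1)$ satisfy $Q(u)=k(k+1)$ and $\cF_q(u)<\infty$. Then there is $\Phi\in G_q$ such that $F=(u\circ\Phi)^*\omega$ and $F_*=u_{k+1,k}^*\omega$ satisfy
\begin{equation}\label{eq:stab}
 \cF_q(u)-\cF_q(u_{k+1,k})\geq c_q\int_{\Sp^3}\big(\abs F+\abs{F_*}\big)^{q-2}\abs{F-F_*}^2\,\rdV.
\end{equation}
The last two assertions of Theorem~\ref{thm1.1} hold for $\cF_q$, with $G_q$ in place of ${\rm Conf}^+(\Sp^3)$.
\end{theorem}

For $q=2$ the least energy is $\pi^2(2k+1)/\log(1+1/k)$. This case is the strong coupling limit of the Faddeev--Skyrme energy on the sphere of radius $\rho$,
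\[
 \mathcal E^\rho_{\rm FS}(u)\coloneqq\rho\int_{\Sp^3}\abs{\rd u}^2\,\rdV+\rho^{-1}\cF_2(u),
\]
and the stability estimate carries the knots over to that model.

\begin{corollary}\label{cor1.4}
Let $k\geq k_0(2)$ and $\epsilon>0$. There is $\rho_0>0$ such that the following holds for $\rho<\rho_0$. Let $u$ be a smooth map with $Q(u)=k(k+1)$ whose energy $\mathcal E^\rho_{\rm FS}$ is at most $1+\rho_0$ times the infimum in its homotopy class. Then, for all $y\in\CP^1$ outside a set of area $\epsilon$, the fiber $u^{-1}(y)$ has a component which is a knot of genus at least $k(k-1)/2$.
\end{corollary}

Let us compare these results with earlier work. In the class $Q=1$, the minimality of the Hopf map is due to Speight--Svensson \cite{SS11} for $\cF_2$ and to Wang--Zhang \cite{WZ26} for $\cF_{3/2}$. The latter paper also treats the Faddeev--Skyrme energy up to the instability threshold found by Ward \cite{Ward99}. For higher charges, exact solutions were constructed in \cite{AFZ99} for $q=3/2$ and by De Carli--Ferreira \cite{DF05} for $q=2$, by imposing a torus symmetry. In the Faddeev--Skyrme model on $\R^3$, Lin--Yang \cite{LY04} obtained minimizers for infinitely many charges, and torus knots appear in the numerical work of Battye--Sutcliffe \cite{BS98}. We know of no earlier proof, for any of these energies, that an explicit knotted map is a global minimizer.

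Our results have two limitations. The threshold $k_0$ comes from a compactness argument, so we do not decide the case $Q=6$, where the candidate is the trefoil. We also do not determine the least energy when $\abs Q$ is neither $k^2$ nor $k(k+1)$.

The proof of \eqref{eq:CSS} uses only that $u^*\omega$ is closed, and among closed forms the constant is optimal for every $Q$. One therefore has to use that $u^*\omega$ comes from a map. We use two facts about the fibers: they are closed curves, and $\alpha$ has the same integral over each of them. A Fourier expansion, as in Hurwitz's proof of the isoperimetric inequality \cite{Hurwitz02}, turns these facts into an inequality for the field (Proposition~\ref{prop:fiber}). It is an equality for $u_{k+1,k}$, and it stays valid after any orientation-preserving diffeomorphism. We choose one diffeomorphism so that the first variation of the inequality matches that of the energy exactly, and a second one to remove the oscillation along the Hopf circles. We then argue by contradiction, following the scheme of Bianchi--Egnell \cite{BE91}. As $k\to\infty$, the problem reduces to the second variation at the Hopf map and the Poincar\'e inequality on $\CP^1$.

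\medskip
\noindent\textit{Organization of the paper.}
Section~\ref{sec2} collects the facts on helicity and on the Seifert maps that we need. Section~\ref{sec3} contains the inequality for closed fibers and the proof of Theorem~\ref{thm1.2}. Theorems~\ref{thm1.1} and~\ref{thm1.3} are proved in Section~\ref{sec4}, and Corollary~\ref{cor1.4} in Section~\ref{sec5}.

\section{Preliminaries}\label{sec2}

\subsection{Fields and helicity}

We write $\fint$ for the mean over $\Sp^3$ and take all $L^p$ norms with respect to it. An unlabelled norm is the $L^2$ norm. Vector fields are identified with $1$-forms by the round metric. The Hopf field is $\xi=\partial_{\vartheta_1}+\partial_{\vartheta_2}$, and $\Sp^3$ is oriented so that $\curl\xi=2\xi$. For a vector field $V$ we put $V_\parallel=V\cdot\xi$ and $V_\perp=V-V_\parallel\xi$.

Let $\cG=\curl\Delta^{-1}$ be the Biot--Savart operator. It maps $L^p$ to $W^{1,p}$ for $1<p<\infty$. Hence it is bounded from $L^{3/2}$ to $L^3$ and compact from $L^2$ to $L^3$. If $B$ is divergence free, then $\curl\cG B=B$, and we set
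\[
 \cH(B)\coloneqq2\fint\cG B\cdot B .
\]
We use the following theorem.

\begin{theorem}[{\cite[Theorem~1.1]{WZ26}}]\label{thm:WZ}
Every divergence-free $B\in L^{3/2}$ satisfies $\cH(B)\leq\norm B_{3/2}^2$. Equality holds if and only if $B\ip\rdV$ is a multiple of $\Phi^*(\xi\ip\rdV)$ for some $\Phi\in{\rm Conf}^+(\Sp^3)$.
\end{theorem}

The field $B_u$ of a map $u$ is defined by $B_u\ip\rdV=u^*\omega$. Thus $\abs{B_u}=\abs{u^*\omega}$ and $\cH(B_u)=Q(u)$. Let
\[
 \cX_Q\coloneqq\text{the closure in $L^{3/2}$ of }\{B_u: u\text{ is smooth and }Q(u)=Q\}.
\]
Smooth maps are dense in $W^{1,3}(\Sp^3,\CP^1)$ by \cite{SU83}, so $B_u\in\cX_{Q(u)}$ for every $u$ in this space. An orientation-preserving diffeomorphism $T$ acts on fields by
\[
 (T_\#B)\ip\rdV=(T^{-1})^*(B\ip\rdV),
\]
and this action preserves $\cX_Q$.

\subsection{Compactness}

Fix $q\geq3/2$. Complete $\xi_1=\xi$ to the standard oriented orthonormal frame $\xi_1,\xi_2,\xi_3$ of Killing fields with $\curl\xi_i=2\xi_i$. We call a divergence-free field $B$ \emph{normalized} if
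\begin{gather}
 \fint\abs B^{3/2}z_1=\fint\abs B^{3/2}z_2=0\qquad\text{(required only if $q=3/2$)},\label{N1}\\
 \fint B\cdot\xi_2=\fint B\cdot\xi_3=0,\qquad\fint B_\parallel\geq0,\label{N2}\\
 \fint z_1\bar z_2B_\parallel=0,\qquad\fint tB_\parallel\leq0.\label{N3}
\end{gather}
Every $B$ can be normalized by an element of $G_q$. Indeed, Hersch's lemma \cite{Hersch70} gives \eqref{N1}, and a rotation gives \eqref{N2}. Finally, ${\rm SU}(2)$ preserves these conditions and acts on $(2z_1\bar z_2,t)\in\Sp^2$ through all rotations, which gives \eqref{N3}.

\begin{lemma}\label{lem:compact}
Let $B_j$ be normalized fields with $\cH(B_j)=1$ and $\limsup\norm{B_j}_q\leq1$. Then $B_j\to\xi$ in $L^q$.
\end{lemma}

\begin{proof}
We follow Lions \cite{Lions85}. By Theorem~\ref{thm:WZ} and H\"older's inequality, $\norm{B_j}_{3/2}\to1$. Pass to a subsequence with $B_j\rightharpoonup B$ in $L^q$, and put $b_j=B_j-B$ and $a_j=\cG b_j$. Then $a_j\to0$ in $L^{3/2}$ and $1=\cH(B)+\cH(b_j)+o(1)$. We may assume that the densities $2a_j\cdot b_j$ and $\abs{b_j}^{3/2}$ converge weakly to measures $h$ and $\mu$.

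Apply Theorem~\ref{thm:WZ} to $\curl(\chi a_j)$ with $\chi$ smooth. In the limit,
\[
 \int\chi^2\,\rd h\leq\Big(\int\abs\chi^{3/2}\,\rd\mu\Big)^{4/3}.
\]
Hence $h(U)\leq\mu(U)^{4/3}$ for Borel sets $U$, and so $h(\Sp^3)\leq\sum_i\mu_i^{4/3}$, where $\mu_i$ are the masses of the atoms of $\mu$. Any weak limit of $\abs{B_j}^{3/2}$ is a probability measure with the same atoms, and it dominates $\abs B^{3/2}$. With $\mu_0=\fint\abs B^{3/2}$ we obtain
\[
 \mu_0+\sum_i\mu_i\leq1\leq\cH(B)+\sum_i\mu_i^{4/3}\leq\mu_0^{4/3}+\sum_i\mu_i^{4/3}.
\]
Thus one of these masses equals $1$. It is not an atom, by \eqref{N1} if $q=3/2$ and by equi-integrability if $q>3/2$. Therefore $\cH(B)=\norm B_{3/2}=\norm B_q=1$, and $B_j\to B$ strongly in $L^q$.

By Theorem~\ref{thm:WZ}, $B$ is a conformal image of $\pm\xi$. The conformal map is an isometry, by \eqref{N1} if $q=3/2$ and because $\abs B\equiv1$ if $q>3/2$. Now \eqref{N2} gives $B=\xi$.
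\end{proof}

\subsection{The second variation at the Hopf field}

For a divergence-free $\beta\in L^2$, put
\[
 \cS(\beta)\coloneqq\norm{\beta_\perp}^2+(q-1)\norm{\beta_\parallel}^2-\cH(\beta).
\]
Let $\bar\beta$ be the average of $\beta$ under the flow of $\xi$, and let $\beta'=\beta-\bar\beta$. The form $\cS$ is invariant under this flow, so $\cS(\beta)=\cS(\bar\beta)+\cS(\beta')$.

\begin{lemma}\label{lem:second}
Let $\beta\in L^2$ be divergence free.
\begin{enumerate}
\item With $H=(\cG\bar\beta)_\parallel$ and $f=\bar\beta_\parallel$, we have $\norm{\bar\beta_\perp}=\norm{\nabla H}$ and
\[
 \cS(\bar\beta)=\norm{\nabla H}^2+4(2-q')\norm H^2+(q-1)\norm{f-2(q'-1)H}^2 .
\]
\item Suppose that $\beta$ is orthogonal to $\xi_2$ and $\xi_3$. If $q=3/2$, suppose also that $\beta_\parallel$ is orthogonal to the linear functions. Then $\cS(\beta')\geq0$, with equality only if $\beta'=0$.
\end{enumerate}
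\end{lemma}

\begin{proof}
(1) The $1$-form $a=\cG\bar\beta$ is invariant, so Cartan's formula gives $\rd H=-\xi\ip\rd a$. Thus $\abs{\nabla H}=\abs{\bar\beta_\perp}$. The form $a-H\xi$ is pulled back from $\CP^1$, and hence
\[
 0=\fint(a-H\xi)\cdot\curl(a-H\xi)=\tfrac12\cH(\bar\beta)-2\fint Hf+2\norm H^2 .
\]
The formula follows by completing the square, since $(q-1)(q'-1)=1$.

(2) For $V=\sum f_i\xi_i$ we have $\operatorname{div}V=\sum\xi_if_i$, and $(\curl-2)V$ has components $\sum_{j,n}\epsilon_{ijn}\xi_jf_n$. The operators $\xi_i$ preserve the degree of spherical harmonics. Hence $\cS$ is diagonal with respect to the degree $p$ of the coefficients $f_i$. From $[\xi_i,\xi_j]=-2\sum_n\epsilon_{ijn}\xi_n$ one finds that $\curl(\curl-2)=p(p+2)$ on divergence-free fields of degree $p$. On these fields the eigenvalues of $\curl$ lie in $\{p+2,-p\}$, and so $\cH(V)\leq\frac2{p+2}\norm V^2$.

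The field $\beta'$ has no component of degree $0$. A component $V$ of degree $p\geq2$ satisfies $\cS(V)\geq\frac12\norm{V_\perp}^2$. The component of degree $1$ satisfies
\[
 \cS(V)\geq\tfrac13\norm{V_\perp}^2+\big(q-\tfrac53\big)\norm{f_1}^2 .
\]
Each $\xi_i$ acts isometrically on linear functions, so $\operatorname{div}V=0$ gives $\norm{f_1}^2\leq2\norm{V_\perp}^2$. If $f_1\neq0$, then $q>3/2$ by hypothesis, and $\cS(V)\geq(q-\frac32)\norm{f_1}^2>0$. If $f_1=0$, then $\cS(V)\geq\frac13\norm{V_\perp}^2$.

Thus $\cS(\beta')\geq0$, and equality forces $\beta'_\perp=0$. A divergence-free field parallel to $\xi$ is invariant under the flow of $\xi$. Since $\beta'$ has zero average, it vanishes.
\end{proof}

\subsection{The Seifert maps}

In the coordinates of the introduction,
\[
 \rdV=\tfrac14\,\rd t\w\rd\vartheta_1\w\rd\vartheta_2,\qquad K\ip\rdV=\tfrac14\,\rd t\w(l\,\rd\vartheta_1-m\,\rd\vartheta_2).
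\]
It follows that
\begin{equation}\label{eq:toric}
 \curl\big(g_1(t)\,\rd\vartheta_1+g_2(t)\,\rd\vartheta_2\big)=\frac4l\,g_1'(t)K\qquad\text{if $mg_1+lg_2$ is constant}.
\end{equation}
For a smooth increasing diffeomorphism $\zeta$ of $[-1,1]$, define the smooth $1$-form
\[
 A_\zeta\coloneqq\tfrac14\big(l(1+\zeta(t))\,\rd\vartheta_1+m(1-\zeta(t))\,\rd\vartheta_2\big).
\]
Then $2A_\zeta\cdot K=ml$, and \eqref{eq:toric} gives
\begin{equation}\label{eq:curls}
 \curl A_\zeta=\zeta'K,\qquad\curl\frac K{\abs K^2}=\frac{2ml\,K}{\abs K^4}.
\end{equation}
From \eqref{eq:seifert} we have $u_{m,l}^*\omega=\rd A_\sigma$. Hence $Q(u_{m,l})=ml$, and the field $B_*$ of $u_{m,l}$ satisfies
\begin{equation}\label{eq:Bstar}
 B_*=\frac{c\,K}{\abs K^{q'}},\qquad\abs{B_*}^{q-2}B_*=\frac{c^{q-1}K}{\abs K^2},\qquad\fint\abs{B_*}^q=c^{q-1},\qquad c\coloneqq\Big(\fint\abs K^{-q'}\Big)^{-1}.
\end{equation}
In particular, $c=ml(m+l)/2$ if $q=3/2$, and $c=(m^2-l^2)/(2\log(m/l))$ if $q=2$ and $m\neq l$.

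\section{An inequality for closed fibers}\label{sec3}

\begin{lemma}\label{lem:loop}
Let $\Gamma$ be a finite union of oriented closed curves in $\Sp^3$ of total length $2\pi L$, and let $\Theta=\frac1{2\pi}\int_\Gamma\xi$. Then, for every integer $k$,
\[
 (2k+1)\Theta\leq L^2+k(k+1).
\]
\end{lemma}

\begin{proof}
The group ${\rm U}(2)$ acts transitively on $\Sp^3$ and preserves length and $\xi$. We may therefore move the curves separately so that they pass through a common point, and join them into one closed curve. Parametrize it by $s\in[0,2\pi]$ with constant speed, and expand it as $\sum_{j\in\mathbb Z}c_je^{ijs}$ with $c_j\in\mathbb C^2$. Then
\[
 \sum\abs{c_j}^2=1,\qquad\sum j\abs{c_j}^2=\Theta,\qquad\sum j^2\abs{c_j}^2=L^2 .
\]
The claim is the inequality $\sum(j-k)(j-k-1)\abs{c_j}^2\geq0$.
\end{proof}

For positive integers $Q$ and $k$, define
\[
 \psi(s)=\psi_{Q,k}(s)\coloneqq\frac1{2k+1}\Big(\frac Qs+\frac{k(k+1)}Q\,s\Big),\qquad s\in I\coloneqq\Big[\frac Q{k+1},\frac Qk\Big],
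\]
and extend $\psi$ to $\R$ by its tangent lines at the endpoints of $I$. Then $\psi$ is convex and has linear growth. It is less than $1$ in the interior of $I$, and at least $1$ elsewhere.

\begin{proposition}\label{prop:fiber}
Let $B\in\cX_Q$, let $A\in L^3$ satisfy $\curl A=B$, and write $B=\abs Be$ with $\abs e=1$. Then
\begin{equation}\label{eq:fiber}
 \fint B_\parallel\leq\fint\abs B\,\psi_{Q,k}(2A\cdot e).
\end{equation}
\end{proposition}

\begin{proof}
Both sides are continuous in $(A,B)\in L^3\times L^{3/2}$, and $A-\cG B$ is a gradient. So we may assume that $B=B_u$, with $u$ and $A$ smooth. Almost every fiber $\Gamma_y=u^{-1}(y)$ is a finite union of closed curves, which we orient by $e$. The coarea formula reads
\begin{equation}\label{eq:coarea}
 \int_{\Sp^3}g\abs B\,\rdV=\int_{\CP^1}\Big(\int_{\Gamma_y}g\,\rd s\Big)\omega(y).
\end{equation}
Let $v$ be a smooth function on $\CP^1$ with mean zero, and write $v\omega=\rd\gamma$. Then
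\[
 \int_{\Sp^3}A\w u^*(v\omega)=\int_{\Sp^3}u^*(\omega\w\gamma)=0 .
\]
By \eqref{eq:coarea}, $\int_{\Gamma_y}A$ is therefore almost everywhere constant. Its integral over $\CP^1$ is $\pi^2Q$, so
\begin{equation}\label{eq:action}
 \int_{\Gamma_y}A=\pi Q\qquad\text{for almost every }y.
\end{equation}

Let $L$ and $\Theta$ be the quantities of Lemma~\ref{lem:loop} for such a fiber. By \eqref{eq:action}, the mean of $2A\cdot e$ over $\Gamma_y$ with respect to arclength is $Q/L$. Moreover, $\Theta/L\leq\psi(Q/L)$. This is Lemma~\ref{lem:loop} if $Q/L\in I$, and it follows from $\Theta\leq L$ otherwise. Jensen's inequality now gives
\[
 \int_{\Gamma_y}e\cdot\xi\,\rd s\leq\int_{\Gamma_y}\psi(2A\cdot e)\,\rd s .
\]
Integrating in $y$ proves \eqref{eq:fiber}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1.2}]
A reflection of $\Sp^3$ changes the sign of $Q$, so let $Q>0$. Theorem~\ref{thm:WZ} and H\"older's inequality give $\cF_q\geq2\pi^2Q^{q/2}$. If $Q=k^2$, then $u_{k,k}$ has field $k\xi$ and attains this bound. Being Lipschitz, it is a limit of smooth maps in $W^{1,2q}$.

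Now let $k<\sqrt Q<k+1$, and suppose that the bound is optimal. Normalize a minimizing sequence and apply Lemma~\ref{lem:compact}. It follows that $\sqrt Q\,\xi\in\cX_Q$. Then \eqref{eq:fiber} with $2A=\sqrt Q\,\xi$ gives $\psi_{Q,k}(\sqrt Q)\geq1$. This is impossible, because $\sqrt Q$ lies in the interior of $I$.
\end{proof}

From now on $(m,l)=(k+1,k)$, $Q=k(k+1)$ and $D=k+\frac12$. With $Y=\partial_{\vartheta_1}-\partial_{\vartheta_2}$ we have
\begin{equation}\label{eq:K}
 K=D\xi+\tfrac12Y,\qquad\abs K^2=Q+Dt+\tfrac12,\qquad2DK_\parallel=\abs K^2+Q.
\end{equation}
Put $e_*=K/\abs K$ and $y_0=1/(2D)$. For $B=\abs Be$ and $s\in\R$, let
\[
 \kappa(B)\coloneqq2\big(\abs K\abs B-K\cdot B\big)=\abs K\abs B\abs{e-e_*}^2,\qquad M(s)\coloneqq\min\{s^2,2\abs s\}.
\]
Equality holds in \eqref{eq:fiber} for every pair $(A_\zeta,\zeta'K)$. The next lemma is the expansion of \eqref{eq:fiber} around such a pair. It bounds a linear functional of the perturbation by terms of second order.

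\begin{lemma}\label{lem:expand}
Let $\zeta$ be a smooth increasing diffeomorphism of $[-1,1]$, with inverse $Z$, and put
\[
 G(y)=(y-y_0)Z'(y)+2Z(y)+2y_0 .
\]
If $B=\zeta'K+b\in\cX_Q$ and $a=\cG b$, then
\begin{equation}\label{eq:expand}
\begin{split}
 \frac{2D}Q\fint G(\zeta(t))\,\zeta'K\cdot a\leq{}&\fint\kappa(B)-\frac1Q\fint(2Dt+1)\,a\cdot b\\
 &+\frac Q{k^3}\fint\abs B\,M\big(2a\cdot e+2A_\zeta\cdot(e-e_*)\big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We apply \eqref{eq:fiber} with $A=A_\zeta+a$. Put $s=2A\cdot e$ and $s_*=2A_\zeta\cdot e_*=Q/\abs K$, so that $s_*\in I=[k,k+1]$. By \eqref{eq:K},
\[
 \psi(s_*)=\xi\cdot e_*,\qquad2D\psi'(s_*)=-\frac{2Dt+1}{2Q}.
\]
Since $\psi''\leq Q/(Dk^3)$ and $\abs{\psi'}\leq1/(2Dk)$, we have
\[
 2D\big(\psi(s)-\psi(s_*)-\psi'(s_*)(s-s_*)\big)\leq\frac Q{k^3}M(s-s_*).
\]
This produces the last term of \eqref{eq:expand}.

For the remaining terms, define
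\[
 \Lambda\coloneqq2D\xi-2K+\frac{2Dt+1}QA_\zeta=-Y+\frac{2Dt+1}QA_\zeta .
\]
By \eqref{eq:K}, $\Lambda\cdot K=0$, and therefore $\abs B\,\Lambda\cdot(e-e_*)=\Lambda\cdot b$. Hence
\begin{align*}
 2D\abs B\big(\psi(s_*)+\psi'(s_*)(s-s_*)-\xi\cdot e\big)
 &=-\abs B(\Lambda+2K)\cdot(e-e_*)-\frac{2Dt+1}Q\,a\cdot B\\
 &=\kappa(B)-\Lambda\cdot b-\frac{2Dt+1}Q\,a\cdot(\zeta'K+b).
\end{align*}
The coefficient of $\rd\vartheta_1$ in $\Lambda$ is $-\frac{1+t}2+\frac{k(2Dt+1)(1+\zeta)}{4Q}$. Thus \eqref{eq:toric} gives
\[
 \curl\Lambda+\frac{2Dt+1}Q\,\zeta'K=\frac1Q\big(2D\zeta-1+2(2Dt+1)\zeta'\big)K=\frac{2D}Q\,G(\zeta(t))\,\zeta'K .
\]
Since $\fint\Lambda\cdot b=\fint\curl\Lambda\cdot a$, the lemma follows.
\end{proof}

\section{The Seifert map minimizes the energy}\label{sec4}

Let $B_*$ be the field of $u_{k+1,k}$. For a field $B=B_*+b$ put
\[
 r(B)\coloneqq\abs B^q-\abs{B_*}^q-q\abs{B_*}^{q-2}B_*\cdot b .
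\]
We recall the elementary estimate
\begin{equation}\label{eq:r}
 C_q^{-1}\,r(B)\leq\big(\abs B+\abs{B_*}\big)^{q-2}\abs b^2\leq C_q\,r(B).
\end{equation}

\begin{proposition}\label{prop:main}
There are $k_0(q)$ and $c_q'>0$ such that, for $k\geq k_0(q)$, every normalized $B\in\cX_{k(k+1)}\cap L^q$ satisfies
\[
 \fint\abs B^q-\fint\abs{B_*}^q\geq c_q'\fint r(B).
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:main}}

Suppose that the proposition is false. Then there are $k_j\to\infty$ and normalized fields $B_j\in\cX_{k_j(k_j+1)}\cap L^q$ such that, dropping the index $j$ from $k_j$ and $B_j$,
\begin{equation}\label{eq:contra}
 \fint\abs B^q-\fint\abs{B_*}^q<\frac1j\fint r(B).
\end{equation}
In particular $B\neq B_*$. All limits are taken as $j\to\infty$, and we pass to subsequences without comment. Put $b=B-B_*$ and $a=\cG b$. By \eqref{eq:Bstar} and \eqref{eq:K}, $\sigma\to{\rm id}$ and $B_*/D\to\xi$ smoothly, and
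\begin{equation}\label{eq:Bpar}
 (B_*)_\parallel=D-\frac{q'-1}2\,t+O(D^{-1}).
\end{equation}

\medskip
\noindent\textit{Step 1. The energy identity.}
Let $\nu=(4-q')/3\in[\frac13,1)$. Define a function $w$ on $[-1,1]$ by
\[
 \Big(\frac{\abs K}D\Big)^{q'-4}=1-\frac{3\nu}{2D}\,w(\sigma(t)).
\]
Then $w\to{\rm id}$ smoothly. Set
\[
 N\coloneqq\frac q2\,Q\,c^{q-2}D^{q'-4},\qquad\delta^2\coloneqq\frac1N\fint r(B),\qquad\ell\coloneqq\frac1D\fint w(\sigma(t))\,B_*\cdot a ,
\]
with $\delta>0$. Note that $N=(1+o(1))\frac q2D^{q-2}$. Since $\cH(B)=\cH(B_*)$,
\begin{equation}\label{eq:hel}
 2\fint B_*\cdot a+\fint a\cdot b=0 .
\end{equation}
Using \eqref{eq:curls}, \eqref{eq:Bstar} and \eqref{eq:hel}, we find
\[
 q\fint\abs{B_*}^{q-2}B_*\cdot b=4N\fint\Big(\frac{\abs K}D\Big)^{q'-4}B_*\cdot a=-N\big(\cH(b)+6\nu\ell\big).
\]
Therefore \eqref{eq:contra} becomes
\begin{equation}\label{eq:energy}
 \Big(1-\frac1j\Big)\delta^2<\cH(b)+6\nu\ell .
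\end{equation}

\medskip
\noindent\textit{Step 2. The blow-up limit.}
By \eqref{eq:r} and \eqref{eq:contra}, $\norm B_q\leq(1+o(1))\sqrt Q$. Lemma~\ref{lem:compact} gives $B/D\to\xi$ in $L^q$. Hence $\fint r(B)=o(D^q)$, that is,
\[
 \delta/D\to0 .
\]
Let $\Omega=\{\abs b\leq\sqrt{\delta D}\}$. By \eqref{eq:r} and $q\geq3/2$, we have $r(B)\gtrsim N\abs b^2$ on $\Omega$ and $r(B)\gtrsim N(\delta D)^{1/4}\abs b^{3/2}$ outside $\Omega$. Thus
\begin{equation}\label{eq:split}
 \norm{b1_\Omega}\lesssim\delta,\qquad\norm{b1_{\Omega^c}}_{3/2}\lesssim\delta\,(\delta/D)^{1/6}=o(\delta).
\end{equation}
It follows that there is a divergence-free $\beta\in L^2$ with
\[
 b/\delta\rightharpoonup\beta\ \text{ in }L^{3/2},\qquad a/\delta\to\cG\beta\ \text{ in }L^3,\qquad\cH(b)/\delta^2\to\cH(\beta).
\]

Decompose $r(B)$ into two nonnegative terms,
\[
 r(B)=\frac{q\abs{B_*}^{q-1}}{2\abs K}\,\kappa(B)+r_1,\qquad r_1=\abs B^q-\abs{B_*}^q-q\abs{B_*}^{q-1}\big(\abs B-\abs{B_*}\big).
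\]
The coefficient of $\kappa(B)$ is $(1+o(1))N$. Uniformly on $\Omega$, we have
\[
 \kappa(B)=\abs{b_\perp}^2+o(1)\abs b^2,\qquad r_1/N=(q-1)b_\parallel^2+o(1)\abs b^2 .
\]
By weak lower semicontinuity there are $\epsilon_1,\epsilon_2\geq0$ such that
\begin{equation}\label{eq:defect}
 \frac1{\delta^2}\fint\kappa(B)\to\norm{\beta_\perp}^2+\epsilon_1,\qquad1=\norm{\beta_\perp}^2+(q-1)\norm{\beta_\parallel}^2+\epsilon_1+\epsilon_2 .
\end{equation}
Let $\lambda=\lim\ell/\delta^2\in[-\infty,\infty]$. Then \eqref{eq:energy} gives
\begin{equation}\label{eq:lower}
 \cS(\beta)+\epsilon_1+\epsilon_2\leq6\nu\lambda .
\end{equation}

We next record the constraints on $\beta$. Let $H$ and $f$ be as in Lemma~\ref{lem:second}. Dividing \eqref{eq:hel} by $D\delta$ gives $\fint H=0$. By its torus symmetry, $B_*$ satisfies the equalities in \eqref{N1}--\eqref{N3}. Hence $\beta$ is orthogonal to $\xi_2$ and $\xi_3$, and
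\begin{equation}\label{eq:fgauge}
 \fint z_1\bar z_2f=0 .
\end{equation}
If $q=3/2$, then \eqref{N1} gives $\fint z_i\big(\frac32\abs{B_*}^{1/2}e_*\cdot b+r(B)\big)=0$. Dividing by $\delta\sqrt D$, we obtain $\fint z_i\beta_\parallel=0$. So Lemma~\ref{lem:second}(2) applies to $\beta$.

\medskip
\noindent\textit{Step 3. Two diffeomorphisms.}
We want to bound $\ell$ by Lemma~\ref{lem:expand}. Since $\delta$ may tend to zero arbitrarily fast, the linear functional in that lemma has to match $\ell$ exactly. Define
\[
 Z(y)\coloneqq c_0+c_1\int_0^1s\,w\big(y_0+s(y-y_0)\big)\,\rd s,
\]
where $c_0,c_1$ are determined by $Z(\pm1)=\pm1$. Since $w\to{\rm id}$ and $y_0\to0$, we have $c_0\to0$, $c_1\to3$ and $Z\to{\rm id}$ smoothly. The function $G$ of Lemma~\ref{lem:expand} is then
\begin{equation}\label{eq:G}
 G=c_1w+2c_0+2y_0 .
\end{equation}
Let $\zeta=Z^{-1}$ and
\[
 \Psi(z_1,z_2)\coloneqq\bigg(\sqrt{\frac{1+Z(\sigma(t))}{1+t}}\,z_1,\ \sqrt{\frac{1-Z(\sigma(t))}{1-t}}\,z_2\bigg).
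\]
This is a diffeomorphism of $\Sp^3$ which commutes with the torus action and tends smoothly to the identity. It satisfies $\Psi^*A_\zeta=A_\sigma$, so $\Psi_\#B_*=\zeta'K$.

Next, fix a smooth divergence-free field $X$, independent of $j$. Let $\phi$ be its flow at time $\delta/D$, and put
\[
 V=[\xi,X],\qquad T=\Psi\circ\phi,\qquad\hat B=T_\#B\in\cX_Q,\qquad\hat b=\hat B-\zeta'K,\qquad\hat a=\cG\hat b .
\]
We have $\hat b=T_\#b+\Psi_\#(\phi_\#B_*-B_*)$, and $\phi_\#B_*-B_*=\delta(V+o(1))$ uniformly. Since $T\to{\rm id}$ smoothly, \eqref{eq:split} shows that $\hat b/\delta$ is the sum of a sequence bounded in $L^2$ and a sequence tending to zero in $L^{3/2}$. Moreover,
\begin{equation}\label{eq:hat}
 \hat b/\delta\rightharpoonup\beta+V\ \text{ in }L^{3/2},\qquad\hat a/\delta\to\cG(\beta+V)\ \text{ in }L^3 .
\end{equation}

\medskip
\noindent\textit{Step 4. The upper bound for $\lambda$.}
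We apply \eqref{eq:expand} to $\hat B$ and examine its terms.

(i) \emph{The left-hand side.} The field $w(\sigma(t))B_*/D$ is divergence free. Let $\eta$ be its image under $\cG$, viewed as a $1$-form. All derivatives of $\eta$ are bounded uniformly in $j$, and $B_*\ip\rd\eta=0$. We have $\ell=\fint\eta\cdot b$. Since $\zeta(t\circ\Psi)=\sigma(t)$, a change of variables gives
\[
 \hat\ell\coloneqq\frac1D\fint w(\zeta(t))\,\zeta'K\cdot\hat a=\fint\eta\cdot(\phi_\#B-B_*)=\ell+\fint(\phi^*\eta-\eta)\cdot(B_*+b).
\]
Here
\[
 \phi^*\eta-\eta=\frac\delta D\big(X\ip\rd\eta+\rd(X\ip\eta)\big)+O(\delta^2/D^2),
\]
and the bracket pairs to zero with $B_*$. As $\norm b_1\lesssim\delta$, we get $\hat\ell=\ell+O(\delta^2/D)$. The analogue of \eqref{eq:hel} for $\hat B$ gives $\fint\zeta'K\cdot\hat a=O(\delta^2)$. By \eqref{eq:G}, the left-hand side of \eqref{eq:expand} is therefore $(6+o(1))\ell+o(\delta^2)$.

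(ii) \emph{The term with $\kappa$.} Write $B=\abs Be$. Let $\tilde e$ be the unit field in the direction of $T^*K=\phi^*K=K-\delta(V+o(1))$. Then, uniformly,
\[
 \tilde e=e_*-\frac\delta D\big(V_\perp+o(1)\big).
\]
On unit vectors the map $v\mapsto\rd T(v)/\abs{\rd T(v)}$ is $(1+o(1))$-Lipschitz. Since $\kappa$ is homogeneous of degree one, a change of variables gives
\begin{align*}
 \fint\kappa(\hat B)&\leq(1+o(1))\,D\fint\abs B\abs{e-\tilde e}^2\\
 &=\fint\kappa(B)+2\delta\fint\abs B(e-e_*)\cdot\big(V_\perp+o(1)\big)+\delta^2\norm{V_\perp}^2+o(\delta^2).
\end{align*}
Now $\abs B(e-e_*)=b-(\abs B-\abs{B_*})e_*$ has norm at most $2\abs b$, and $e_*\cdot V_\perp\to0$ uniformly. By \eqref{eq:defect},
\[
 \limsup\frac1{\delta^2}\fint\kappa(\hat B)\leq\norm{(\beta+V)_\perp}^2+\epsilon_1 .
\]

(iii) \emph{The remaining terms.} By \eqref{eq:hat}, $\fint\abs{\hat a}\abs{\hat b}\lesssim\delta^2$. So the second term on the right of \eqref{eq:expand} is $O(\delta^2/D)$. In the last term, write $\hat B=\abs{\hat B}\hat e$ and split the argument of $M$ as $s_1+s_2+s_3$, where
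\[
 s_1=2\hat a\cdot\hat e,\qquad s_2=(2A_\zeta-K)\cdot(\hat e-e_*),\qquad s_3=K\cdot(\hat e-e_*).
\]
For every $\epsilon>0$ there is $C_\epsilon$ with
\[
 M(s_1+s_2+s_3)\leq(1+\epsilon)M(s_1)+C_\epsilon\big(M(s_2)+M(s_3)\big).
\]
Since $2A_{\rm id}=K-Y$ and $\zeta\to{\rm id}$ smoothly, we have $\abs{2A_\zeta-K}=o(D)$ uniformly. Therefore
\[
 \abs{\hat B}M(s_2)\leq\abs{\hat B}s_2^2\leq o(D)\kappa(\hat B),\qquad\abs{\hat B}M(s_3)\leq2\abs{\hat B}\abs{s_3}=\kappa(\hat B).
\]
As $Q/k^3=(1+o(1))/D$, both contribute $o(\delta^2)$, by (ii).

On $\{\abs{\hat b}>D\}$ we have $\abs{\hat B}M(s_1)\lesssim\abs{\hat a}\abs{\hat b}$, which contributes $O(\delta^2/D)$. On $\{\abs{\hat b}\leq D\}$ we use $M(s_1)\leq s_1^2$. There $\abs{\hat B}/D$ is bounded. Moreover $\hat B/D\to\xi$ in measure, and $\hat a/\delta$ converges in $L^2$. Hence the last term of \eqref{eq:expand} is at most
\[
 4\delta^2\norm{(\cG(\beta+V))_\parallel}^2+o(\delta^2).
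\]

Combining (i)--(iii), we obtain
\[
 6\lambda\leq\norm{(\beta+V)_\perp}^2+\epsilon_1+4\norm{(\cG(\beta+V))_\parallel}^2
\]
for every $V=[\xi,X]$ with $X$ smooth and divergence free. The operator $[\xi,\cdot]$ preserves each eigenspace of $\curl$ on divergence-free fields and is skew-adjoint there. Its range is therefore dense among the divergence-free $L^2$ fields with zero average under the flow of $\xi$. Letting $V\to-\beta'$ and using Lemma~\ref{lem:second}(1), we conclude that
\begin{equation}\label{eq:upper}
 6\lambda\leq\norm{\nabla H}^2+4\norm H^2+\epsilon_1 .
\end{equation}

\medskip
\noindent\textit{Step 5. The contradiction.}
Combine \eqref{eq:lower}, \eqref{eq:upper} and Lemma~\ref{lem:second}(1). Since $q'-1=3(1-\nu)$, the result is
\[
 \cS(\beta')+(1-\nu)\big(\norm{\nabla H}^2-8\norm H^2\big)+(q-1)\norm{f-2(q'-1)H}^2+(1-\nu)\epsilon_1+\epsilon_2\leq0 .
\]
The function $H$ descends to $\CP^1$ and has mean zero. The first positive eigenvalue of $\CP^1$ is $8$, with eigenfunctions $t$, ${\rm Re}(z_1\bar z_2)$ and ${\rm Im}(z_1\bar z_2)$. Together with Lemma~\ref{lem:second}(2), this shows that all five terms are nonnegative. Hence they all vanish, and equality holds in \eqref{eq:upper}. By \eqref{eq:fgauge}, there is $\tau\in\R$ with
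\[
 \beta'=0,\qquad\epsilon_1=\epsilon_2=0,\qquad H=\tau t,\qquad f=2(q'-1)\tau t .
\]
By \eqref{eq:defect}, $\tau\neq0$.

Since $\fint t^2=1/3$, equality in \eqref{eq:upper} gives $\ell/\delta^2\to2\tau^2/3$. On the other hand, the definition of $\ell$ gives $\ell/\delta\to\fint tH=\tau/3$. Therefore $\delta\to1/(2\tau)$. With \eqref{eq:Bpar} we arrive at
\[
 \fint tB_\parallel=\fint t(B_*)_\parallel+\delta\fint t\,\frac{b_\parallel}\delta\ \longrightarrow\ -\frac{q'-1}6+\frac{q'-1}3>0 .
\]
This contradicts \eqref{N3}, and Proposition~\ref{prop:main} is proved. \qed

\subsection{Proof of Theorems~\ref{thm1.1} and~\ref{thm1.3}}

Choose $\Phi\in G_q$ so that the field of $v=u\circ\Phi$ is normalized. Proposition~\ref{prop:main} and \eqref{eq:r} give \eqref{eq:stab}. The value of the minimum is given by \eqref{eq:Bstar}. Since $u_*=u_{k+1,k}$ is a limit of smooth maps in $W^{1,2q}$, this is also the infimum over smooth maps.

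Let $u$ be a Lipschitz minimizer. By \eqref{eq:stab}, $v^*\omega=u_*^*\omega$. This form vanishes nowhere and its kernel is spanned by $K$, so $\rd v(K)=0$ almost everywhere. Hence $v$ is constant on the orbits of $K$. As $k$ and $k+1$ are coprime, these orbits are exactly the fibers of $u_*$. Thus $v=h\circ u_*$ with $h$ continuous.

Away from the circles $\{t=\pm1\}$, the map $u_*$ is a smooth submersion with bounded differential and with Jacobian bounded below. It follows that $h$ is Lipschitz and that $h^*\omega=\omega$ almost everywhere. So $h$ is a quasiregular map of degree one. It is open and discrete by Reshetnyak's theorem \cite{Reshetnyak89}, and is therefore a quasiconformal homeomorphism. Its inverse is Lipschitz because the Jacobian of $h$ equals $1$. Conversely, every map $h\circ u_*\circ\Phi$ of the stated form has the same energy and Hopf invariant as $u_*$.

Finally, a $C^1$ minimizer $v$ would be a submersion, and so would be injective on a small disc transverse to the circle $\{z_2=0\}$. But $u_*$ is not injective on any such disc. Hence no smooth minimizer exists. \qed

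\section{Knots in the Faddeev--Skyrme model}\label{sec5}

\begin{proof}[Proof of Corollary~\ref{cor1.4}]
Let $q=2$, fix $k$, and write $u_*=u_{k+1,k}$. Below, $o(1)$ denotes quantities that tend to zero as $\rho_0\to0$, uniformly in $u$. Comparison with $u_*$ gives
\[
 \cF_2(u)\leq(1+\rho_0)\Big(\cF_2(u_*)+\rho_0^2\int_{\Sp^3}\abs{\rd u_*}^2\,\rdV\Big)=\cF_2(u_*)+o(1).
\]
By Theorem~\ref{thm1.3}, after a rotation the field $B=\abs Be$ of $u$ satisfies $\norm{B-B_*}=o(1)$. Then $A=\cG B$ and $A_*=\cG B_*$ satisfy $\norm{A-A_*}=o(1)$. By \eqref{eq:coarea}, for $y$ outside a set of area $o(1)$, the fiber $\Gamma_y$ is regular and
\begin{equation}\label{eq:goodfiber}
 \int_{\Gamma_y}\big(\abs{e-e_*}+\abs{A-A_*}\big)\,\rd s=o(1).
\end{equation}
Since $A_*$ is bounded, \eqref{eq:action} shows that such a fiber has length at least $2L_0$, where $L_0>0$ depends only on $k$.

By \eqref{eq:coarea} again, the mean length of $\Gamma_y\cap\{\abs t>1-s_0\}$ is at most $Cs_0+o(1)$. Fix $s_0>0$ small in terms of $\epsilon$ and $k$. Then, for $y$ outside a set of area $\epsilon$, \eqref{eq:goodfiber} holds and $\Gamma_y\cap\{\abs t\leq1-s_0\}$ has length at least $L_0$. For such $y$, let $\Gamma'$ be the union of the components of $\Gamma_y$ that meet $\{\abs t\leq1-s_0\}$.

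The map $u_*$ is Lipschitz and $\rd u_*(e_*)=0$. By \eqref{eq:goodfiber}, it sends each component of $\Gamma'$ into a disc $U\subset\CP^1$ of radius $o(1)$. The set $u_*^{-1}(U)$ lies in $\{\abs t\leq1-s_0/2\}$ and is a tubular neighborhood of a $(k,k+1)$ torus knot. On $\{\abs t\leq1-s_0/2\}$ the closed form $\rd\vartheta_1-\rd\vartheta_2$ is bounded and takes the value $1$ on $K$. Hence
\[
 \int_{\Gamma'}(\rd\vartheta_1-\rd\vartheta_2)\geq\frac{L_0}{k+1}-o(1)>0 .
\]
Some component of $\Gamma'$ therefore has nonzero winding number in its solid torus. By Schubert's inequality \cite{Schubert53}, its genus is at least that of the core, which is $k(k-1)/2$.
\end{proof}

\end{document}
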